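\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RE}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}
\title[The De Gregorio model near its excited states]{The stability--instability dichotomy for the De Gregorio model near all excited states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The excited states $-\sin n\theta$, $n\ge2$, of the De Gregorio model on the torus are known to be unstable. We determine the behavior of all sufficiently regular solutions which start near them. The linearized operator has exactly $n-1$ unstable eigenvalues, and they are real. For the nonlinear equation there is a Lipschitz manifold of initial data of codimension $n-1$. Solutions starting off it leave a fixed $L^2$ neighborhood of the state and of all its rotations. Solutions starting on it are global and converge exponentially to a traveling wave, which has corners unless $n$ conserved slopes coincide. We also find an explicit Lyapunov functional. It shows that odd data of arbitrary size, with the same signs and simple zeros as $-\sin n\theta$ and the same period, converge exponentially to a multiple of $-\sin n\theta$. No step is computer-assisted.
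\end{abstract}
\maketitle

{\bf Key words:} De Gregorio model, excited states, unstable spectrum, center-stable manifold, Lyapunov functional.

{\bf MSC 2020:} 35B35, 35B40, 35Q35, 37L10.

\section{Introduction}

Constantin, Lax and Majda \cite{CLM} proposed the equation $\partial_t\omega=\omega H\omega$ as a one-dimensional model of vortex stretching. We work on $\T=\R/2\pi\mathbb Z$, where the Hilbert transform is
\[
H\omega(\theta)=\frac1{2\pi}\,\mathrm{p.v.}\int_{-\pi}^{\pi}\cot\frac{\theta-\phi}{2}\,\omega(\phi)\,d\phi .
\]
Restoring the convection term gives the De Gregorio model \cite{DG}
\begin{equation}\label{DG}
\partial_t\omega+[u,\omega]=0,\qquad u'=H\omega,\qquad u(t,0)=0 .
\end{equation}
Here a prime means $\partial_\theta$ and $[a,b]=ab'-a'b$. The last condition is a gauge. Any other gauge changes the solution by a time-dependent rotation \cite{JSS}, so steady states of \eqref{DG} are traveling waves in the gauge $\int u=0$.

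On the line the model blows up from smooth data \cite{CHH}; see \cite{EJ} for rough data. On the torus, computations \cite{OSW,JSS} suggest that smooth solutions are global and generically approach a ground state $A\sin(\theta-\theta_0)$. Jia, Stewart and \v Sver\'ak \cite{JSS} proved this near the ground states. Lei, Liu and Ren \cite{LLR} gave a second proof and obtained global existence for data of one sign. Chen \cite{Chen} proved global existence for odd data with one sign on a half period, under mild further conditions. Hou, Qin and Song \cite{HQS} extended this to the generalized model of \cite{OSW}. These theorems for large data do not identify a limit as $t\to\infty$.

Guo and Jiu \cite{GJ} studied odd perturbations of the first excited state $-\sin2\theta$. For a cone of data they proved linear growth in a weighted norm, at an exponential rate between $\sqrt{1/50}$ and $\sqrt{3/5}$, and they deduced nonlinear instability in the Lipschitz sense. They also proved decay of small odd $\pi$-periodic perturbations. More recently, Pascual-Caballo \cite{PC} proved with interval arithmetic that for every $n\ge2$ the linearization at $-\sin n\theta$ has an eigenvalue in $(0.56,0.6)$. He showed that small $H^2$ perturbations along an eigenfunction leave a fixed $H^1$ neighborhood of the state.

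In this paper we find all the unstable eigenvalues and decide, for every small $H^3$ perturbation, whether it escapes or converges. Fix $n\ge1$ and put
\[
\Omega=-\sin n\theta,\qquad U=\tfrac1n\sin n\theta,\qquad \theta_j=2\pi j/n .
\]
Let $\langle\eta\rangle$ be the mean of $\eta$, and let $G\eta$ be the primitive of $H\eta$ with mean zero. In the gauge $\int u=0$ the linearized equation is $\partial_t\eta=L\eta$, where
\begin{equation}\label{L}
L\eta=-[U,\eta]-[G\eta,\Omega]=-[U,\eta+nG\eta].
\end{equation}
(The operator in \cite{GJ} has the opposite sign.) The field $U$ is repelling at the points $\theta_j$ and attracting at the midpoints between them. Our norms require two additional derivatives near the repelling points. Let $\zeta=\zeta_0(\cos n\theta)$, where $\zeta_0$ is smooth and nondecreasing, $\zeta_0=0$ on $(-\infty,\frac1{16}]$ and $\zeta_0=1$ on $[\frac18,\infty)$. For $m=0,1$ let $X_m\subset H^m$ be the closure of $C^\infty(\T)$ in the norm
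\[
\|\eta\|_{X_m}^2=\|\eta\|_{H^m}^2+\|\zeta^2\eta^{(m+2)}\|_{L^2}^2 .
\]
Thus $H^3\subset X_1\subset X_0\subset L^2$.

Our first result concerns the linearized equation, for complex-valued functions.

\begin{theorem}\label{thm1}
The operator $L$ generates a $C_0$-semigroup $S(t)$ on $X_0$. Its spectrum in $\{\RE z\ge0\}$ consists of the eigenvalue $0$, of algebraic multiplicity $n+2$, and of $n-1$ positive eigenvalues $\lambda(j/n)$, $1\le j\le n-1$, listed with multiplicity. There are eigenfunctions $\varphi_j\in X_1$, bounded functionals $\xi_j$ on $X_0$, a projection $P_c$ of rank $n+2$ and $\gamma>0$ such that
\begin{equation}\label{expansion}
\Big\|S(t)\eta-\sum_{j=1}^{n-1}e^{\lambda(j/n)t}\xi_j(\eta)\varphi_j-P_c\eta-t\langle\eta\rangle\cos n\theta\Big\|_{X_0}\le Ce^{-\gamma t}\|\eta\|_{X_0}.
\end{equation}
The number $\lambda(\alpha)=\lambda(1-\alpha)$ depends only on $\alpha$. It satisfies $0.59<\lambda(\frac12)<0.6$, and $\lambda(\alpha)^2=\frac32\alpha+O(\alpha^2)$ as $\alpha\to0$.
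\end{theorem}

Write $\xi=(\xi_1,\dots,\xi_{n-1})$. By \eqref{expansion}, a linear solution grows exponentially if and only if $\xi(\eta)\ne0$. For $n=2$ the rate is then exactly $\lambda(\frac12)$.

We turn to the nonlinear problem. A function close to $\Omega$ in $X_1$ has exactly one zero $z_j$ near each $\theta_j$. After a rotation we may assume $z_0=0$, so we take perturbations in $\mathcal H=\{\eta\in H^3(\T;\R):\eta(0)=0\}$. The vector
\[
I(\omega)=\big(\langle\omega\rangle,\ \omega'(z_0),\dots,\omega'(z_{n-1})\big)\in\R^{n+1}
\]
is conserved by \eqref{DG}. We shall see that $\mathcal H=W\oplus V$, where $W=\mathcal H\cap\ker\xi$ and
\[
V=\operatorname{span}\big(\{\sin j\theta:1\le j\le n/2\}\cup\{1-\cos j\theta:1\le j<n/2\}\big),\qquad \dim V=n-1 .
\]

\begin{theorem}\label{thm2}
There are $r,\eps_0,\gamma,C>0$ and a map $\Phi:\{w\in W:\|w\|_{X_1}\le r\}\to V$, Lipschitz for the $X_0$ norm, with $\|\Phi(w)\|_{X_1}=o(\|w\|_{X_0})$ as $\|w\|_{X_1}\to0$, such that the following holds. Let $\omega$ solve \eqref{DG} with $\omega_0=\Omega+w+a$, where $w\in W$, $a\in V$ and $\|w\|_{X_1},\|a\|_{X_1}\le r$.

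(1) If $a\neq\Phi(w)$, the solution exists up to a time $t_*\le C(1+|\log\|a-\Phi(w)\|_{X_1}|)$ at which
\begin{equation}\label{escape}
\|\omega(t_*,\cdot+2\pi/n)-\omega(t_*,\cdot)\|_{L^2}\ge\eps_0 .
\end{equation}

(2) If $a=\Phi(w)$, the solution is global, and there is a steady state $\omega_*\in X_1$ of \eqref{DG} with
\[
\|\omega(t)-\Omega\|_{X_1}\le C\|w\|_{X_1},\qquad \|\omega(t)-\omega_*\|_{X_0}\le Ce^{-\gamma t}\|w\|_{X_1}\qquad(t\ge0).
\]

(3) The limit $\omega_*$ depends only on $I(\omega_0)$, and every value of $I$ near $I(\Omega)$ occurs. If the $n$ slopes $\omega_0'(z_j)$ are equal, then $\omega_*=-A\sin n\theta+B(1-\cos n\theta)$ for some constants $A,B$. Otherwise $\omega_*$ is Lipschitz but not $C^1$.
\end{theorem}

\begin{remark}
By \eqref{escape}, $\omega(t_*)$ has $L^2$ distance at least $\eps_0/2$ from every function $A\sin n(\theta-\theta_0)+B$, in any gauge. For $n\ge2$ this happens for an open dense set of small perturbations. For example, it happens for $\omega_0=-\sin n\theta+\eps\sin j\theta$ with $1\le j<n$ and any small $\eps\neq0$, because $\xi(\sin j\theta)\ne0$ (Section \ref{sec4}). This strengthens the instability statements of \cite{GJ,PC}. Data of period $2\pi/n$ cannot satisfy \eqref{escape}, so they fall under (2). For $n=1$ we have $V=\{0\}$, and the theorem is a version of the results of \cite{JSS,LLR}. Smallness in $H^1$ alone would not suffice, in view of the blow-up examples in \cite{Chen}.
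\end{remark}

The last theorem has no smallness hypothesis. For $n=2$ it is a large-data counterpart of the stability theorem of \cite{GJ}, which allows rougher perturbations.

\begin{theorem}\label{thm3}
Let $\omega_0\in H^3$ be odd, $2\pi/n$-periodic and negative on $(0,\pi/n)$, with $\omega_0'(0)\,\omega_0'(\pi/n)\ne0$. Put $A=-\omega_0'(0)/n$. Then the solution of \eqref{DG} is global, and there are $C,\gamma>0$, depending on $\omega_0$, such that
\[
\|\omega(t)+A\sin n\theta\|_{X_1}\le Ce^{-\gamma t}\qquad(t\ge0).
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $\omega_0$ be as in Theorem \ref{thm3} with $n=1$. Every datum in an $H^3$ neighborhood of $\omega_0$, with no symmetry assumed, has a global solution. Up to a time-dependent rotation, it converges uniformly and exponentially to a function $-A\sin\theta+B(1-\cos\theta)$. If the mean is zero, the limit is a ground state.
\end{corollary}

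\begin{remark}
Global existence in Theorem \ref{thm3} is known \cite{Chen,HQS}; the convergence is the new assertion. We do not prove that the escaping solutions of Theorem \ref{thm2} tend to a ground state, nor that general smooth data have global solutions.
\end{remark}

To prove Theorem \ref{thm1} we split the Fourier modes into residue classes modulo $n$, as in \cite{PC}. We then combine neighboring modes, which is the device used in \cite{LLR} to reveal dissipation. The new point is an explicit quadratic form on each nonzero class which decreases strictly and has exactly one negative direction. The count then follows as in the classical inertia theorem \cite{OS}. A monotone indefinite form also underlies the argument of \cite{GJ} for $n=2$. Theorem \ref{thm2} is proved by Hadamard's method of invariant cones. We bound solutions in $X_1$ and their differences in $X_0$, and we control the neutral directions by the conserved slopes, whose role was pointed out in \cite{JSS}. For Theorem \ref{thm3} we use the Lyapunov functional \eqref{F}. Its leading term is a weighted form of $\int(\omega')^2/\omega$, a quantity introduced in \cite{LLR} and used with weights in \cite{Chen}. Moments of $1/\omega$ were used in \cite{HQS} to prove blow-up for the generalized model.

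Section \ref{sec2} collects preliminaries and Section \ref{sec3} contains the energy estimates. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}. The bounds on $\lambda(\alpha)$ are in the Appendix. Positive constants $C,c$ may depend on $n$ and change from line to line, and $\|\cdot\|$ is the norm of $L^2(\T)$.

\section{Preliminaries}\label{sec2}

We use the standard local theory; see \cite{OSW} and \cite[Section 3]{HQS}.

\begin{lemma}\label{local}
For real $\omega_0\in H^3$, \eqref{DG} has a unique maximal solution in $C([0,T_*);H^3)\cap C^1([0,T_*);H^2)$, which is smooth if $\omega_0$ is. It depends continuously on $\omega_0$ in $C([0,T];H^1)$ for $T<T_*$. It can be continued as long as its $H^1$ norm is bounded, and $\|\omega(t)\|_{H^3}\le C\|\omega_0\|_{H^3}\exp(C\int_0^t\|\omega\|_{H^1})$.
\end{lemma}

The mean is conserved because $\int\omega H\omega=0$. If $\psi_t$ is the flow of $u$, then $\omega(t,\psi_t)=\psi_t'\,\omega_0$. Moreover,
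\begin{equation}\label{slope}
\partial_t\omega'+u\omega''=\omega u'' .
\end{equation}
Hence the zeros of $\omega$ move with the flow and keep their slopes. In particular, $\omega(t,0)=0$ if $\omega_0(0)=0$, and $I$ is conserved while the solution is near $\Omega$ in $X_1$.

If $b$ is smooth, then $bH-Hb$ has a smooth kernel. It follows that $H$ is bounded on $X_m$.

\begin{lemma}\label{interp}
We have $\|\phi'\|_{X_0}\le \|\phi\|_{X_1}$ and
\[
\|\zeta\phi\|_{L^\infty}+\|\zeta\phi'\|+\|\zeta H\phi\|_{L^\infty}+\|\zeta H\phi'\|\le C\|\phi\|^{1/2}\|\phi\|_{X_0}^{1/2}.
\]
\end{lemma}
\begin{proof}
The first bound is immediate. For the second, apply $\int\zeta^2|\phi'|^2=-\RE\int\zeta^2\bar\phi\phi''+\frac12\int(\zeta^2)''|\phi|^2$ and the Sobolev inequality to $\phi$ and to $H\phi$.
\end{proof}

\begin{lemma}\label{ehr}
Let $\mathcal K$ be a compact operator from $X_m$ to a Banach space, for instance a bounded functional. For each $\kappa>0$ there is $C_\kappa$ with $\|\mathcal K\phi\|\le\kappa\|\phi\|_{X_m}+C_\kappa\|\phi\|_{H^{-1}}$.
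\end{lemma}
\begin{proof}
A sequence which is bounded in $X_m$ and tends to $0$ in $H^{-1}$ tends weakly to $0$ in $X_m$. Its image under $\mathcal K$ therefore tends to $0$ in norm.
\end{proof}

The next statement is \cite[Theorem V.3.7]{EN}.

\begin{lemma}\label{qc}
Let $S(t)$ be a $C_0$-semigroup with $\|S(t_0)-\mathcal K\|<1$ for some $t_0>0$ and some compact $\mathcal K$. Then the spectrum of the generator in $\{\RE z\ge0\}$ consists of finitely many poles of finite algebraic multiplicity. If $P$ is the sum of their spectral projections, then $\|S(t)(1-P)\|\le Ce^{-\gamma t}$ for some $\gamma>0$.
\end{lemma}

\section{Energy estimates}\label{sec3}

The operator $L$ is the sum of $-U\partial_\theta$ and an operator bounded on every $H^s$. So it generates a $C_0$-group $S(t)$ on every $H^s$. The following lemma shows that the $X_m$ norms are damped up to a much weaker norm.

\begin{lemma}\label{damp}
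There are $\eps_1,\gamma_1,C>0$ such that
\begin{equation}\label{LY}
\|\delta(t)\|_{X_m}^2\le Ce^{-2\gamma_1t}\|\delta(0)\|_{X_m}^2+C\int_0^te^{-2\gamma_1(t-\tau)}\|\delta(\tau)\|_{H^{-1}}^2\,d\tau
\end{equation}
in each of the following cases, where solutions of \eqref{DG} are those of Lemma \ref{local}.

(a) $m\in\{0,1\}$ and $\delta(t)=S(t)\delta(0)$.

(b) $m=0$ and $\delta=\omega^1-\omega^2$ for two solutions with $\|\omega^i-\Omega\|_{X_1}\le\eps_1$ on $[0,t]$.

(c) $m=1$ and $\delta=\omega-\Omega$ for a solution with $\|\delta\|_{H^1}\le\eps_1$ on $[0,t]$.
\end{lemma}

\begin{proof}
We may take $\delta$ real. In (b) the regularity in Lemma \ref{local} justifies the computations below. In (a) and (c) we prove the estimate for smooth data and pass to the limit, using Lemma \ref{local} and weak lower semicontinuity in (c).

{\bf Step 1. The differentiated equations.}
Let $v$ be the velocity of $\delta$, so $v'=H\delta$. Put $\tilde\eta=0$ in (a), $\tilde\eta=\frac12(\omega^1+\omega^2)-\Omega$ in (b), and $\tilde\eta=\delta$ in (c). Let $\tilde v$ be the velocity of $\tilde\eta$ and $\tilde u=U+\tilde v$. In (b) the equation is
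\begin{equation}\label{diff}
\partial_t\delta=-[U+\tilde v,\delta]-[v,\Omega+\tilde\eta].
\end{equation}
In all three cases, for $k\in\{m,m+2\}$ the function $\phi=\delta^{(k)}$ satisfies
\[
\partial_t\phi=-\tilde u\phi'-(k-1)\tilde u'\phi+(\Omega+\tilde\eta)H\phi+R_k+R_k^* .
\]
Here $R_k$ is a linear combination, with fixed smooth coefficients, of $v$ and of $\delta^{(i)},H\delta^{(i)}$ with $i<k$. In (a), $R_k^*=0$. In (b),
\[
R_0^*=-v\tilde\eta',\qquad R_2^*=\tilde v''\delta'+\tilde v'''\delta-v\tilde\eta'''-v'\tilde\eta''+v''\tilde\eta' .
\]
In (c), $R_1^*=0$ and $R_3^*=2v'''\delta'$. In each product other than $v\tilde\eta'''$, attach one factor $\zeta$ to each function and use Lemma \ref{interp}. This gives
\begin{equation}\label{Rstar}
\|R_m^*\|+\|\zeta^2R_{m+2}^*\|\le C\eps_1\|\delta\|_{X_m}.
\end{equation}
By the same lemma, the maps taking $\delta$ to $\zeta\delta^{(m)}$, $R_m$ and $\zeta^2R_{m+2}$ are bounded from $X_m$ to $H^1$. They are thus compact into $L^2$, and Lemma \ref{ehr} gives
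\begin{equation}\label{Rcomp}
\|\zeta\delta^{(m)}\|+\|R_m\|+\|\zeta^2R_{m+2}\|\le\kappa\|\delta\|_{X_m}+C_\kappa\|\delta\|_{H^{-1}} .
\end{equation}
For a smooth weight $b\ge0$,
\[
\frac12\frac d{dt}\int b\phi^2=\int\Big(\frac12\tilde ub'+\Big(\frac32-k\Big)\tilde u'b\Big)\phi^2+\int b(\Omega+\tilde\eta)\phi H\phi+\int b\phi(R_k+R_k^*).
\]
The term $\int b\Omega\,\phi H\phi=\frac12\int\phi\,(b\Omega H-Hb\Omega)\phi$ is $O(\|\delta\|_{H^{-1}}^2)$.

{\bf Step 2. The case $k=m$.}
Take $b=2+y$ with $y=\cos n\theta$. Then $\frac12Ub'+(\frac32-k)U'b$ equals $2y^2+3y-\frac12$ for $k=0$ and $y^2+y-\frac12$ for $k=1$. Both are at most $-\frac3{32}$ for $-1\le y\le\frac18$, and $\zeta=1$ for $y\ge\frac18$. So, provided only that $\|\tilde\eta\|_{L^\infty}+\|H\tilde\eta\|_{L^\infty}$ is small,
\begin{equation}\label{low}
\frac12\frac d{dt}\int b\phi^2\le-\frac1{16}\|\phi\|^2+C\|\zeta\phi\|^2+C\|\delta\|_{H^{-1}}^2+C\|\phi\|\big(\|R_m\|+\|R_m^*\|\big).
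\end{equation}

{\bf Step 3. The case $k=m+2$.}
Take $b=\zeta^4$. We have $U\zeta'\le0$, and $|U|\ge c$ on the support of $\zeta'$. For small $\eps_1$ it follows that $\tilde ub'\le0$. Also $\tilde u'\ge\frac1{20}$ on the support of $\zeta$, and $\frac32-k\le-\frac12$. Hence
\[
\frac12\frac d{dt}\|\zeta^2\phi\|^2\le-\frac1{40}\|\zeta^2\phi\|^2+C\eps_1\|\delta\|_{X_m}^2+C\|\delta\|_{H^{-1}}^2+\|\delta\|_{X_m}\|\zeta^2(R_k+R_k^*)\| .
\]
The mean of $\delta$ is constant, and $\mathcal E=\langle\delta\rangle^2+\int(2+\cos n\theta)(\delta^{(m)})^2+\|\zeta^2\delta^{(m+2)}\|^2$ is comparable to $\|\delta\|_{X_m}^2$. Add the two inequalities and use \eqref{Rstar} and \eqref{Rcomp} with small $\eps_1$ and $\kappa$. We get $\frac d{dt}\mathcal E\le-2\gamma_1\mathcal E+C\|\delta\|_{H^{-1}}^2$, which gives \eqref{LY}.
\end{proof}

\section{The linearized equation around $-\sin n\theta$}\label{sec4}

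\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf Step 1. Reduction to finitely many eigenvalues.}
By \eqref{LY} and density, $S(t)$ is a $C_0$-semigroup on $X_m$, and
\[
\|S(t)\eta\|_{X_m}\le Ce^{-\gamma_1t}\|\eta\|_{X_m}+C(t)\|\eta\|_{H^{-1}} .
\]
Let $P_N$ be orthogonal projections of finite rank in $X_m$ which tend strongly to the identity. The embedding $X_m\subset H^{-1}$ is compact, so $\|1-P_N\|_{X_m\to H^{-1}}\to0$. Hence $\|S(t)-S(t)P_N\|<1$ for large $t$ and then large $N$. Lemma \ref{qc} thus applies in $X_0$ and in $X_1$. Call the two projections $P^{(0)}$ and $P^{(1)}$, and let $E$ be the range of $P^{(0)}$.

For $\eta\in X_1$ we have $P^{(1)}\eta\in E$, while $S(t)(\eta-P^{(1)}\eta)\to0$ in $X_0$. Therefore $P^{(0)}\eta=P^{(1)}\eta$. Since $X_1$ is dense in $X_0$ and $\dim E<\infty$, we conclude that $E\subset X_1$. If $\eta\in E$, then $L\eta\in H^1$, and so $U\eta'\in H^1$ and $U\eta''\in L^2$. Also $\zeta^2\eta''\in L^2$. As $1+e^{-in\theta}$ is a combination of $U$ and $\zeta^2$ with smooth coefficients,
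\begin{equation}\label{reg}
(1+e^{-in\theta})\eta''\in L^2\qquad(\eta\in E).
\end{equation}

{\bf Step 2. The infinite-dimensional ODE system.}
For $0\le j<n$ put $\alpha=j/n$. We say that $\eta$ is of class $j$ if $\eta=\sum_{k\in\alpha+\mathbb Z}\eta_ke^{ink\theta}$. The operator $L$ preserves each class, so $E=\bigoplus_jE^j$. For $k\neq0$ set
\[
q_k=(k^2-1)\Big(1-\frac1{|k|}\Big)\eta_k,\qquad d_k=\operatorname{sgn}(k)\,d(|k|),\qquad d(k)=\frac{(k-1)^2(k+1)}{2k^2}.
\]
Put also $q_0=-\eta_0$. Since $[U,e^{ink\theta}]=\frac{k-1}2e^{in(k+1)\theta}-\frac{k+1}2e^{in(k-1)\theta}$, formula \eqref{L} gives
\begin{equation}\label{Lq}
(L\eta)_k=\frac{q_{k+1}-q_{k-1}}{2k}\qquad(k\ne0).
\end{equation}
Along a solution, $\dot q_k=d_k(q_{k+1}-q_{k-1})$. Thus $s_k=q_k+q_{k+1}$ satisfies
\begin{equation}\label{ssys}
\dot s_k=d_{k+1}(s_{k+1}-s_k)+d_k(s_k-s_{k-1})\qquad(k\ne0,-1).
\end{equation}
The $s_k$ are the coefficients of $-(1+e^{-in\theta})(n^{-2}\partial_\theta^2+1)(\eta+nG\eta)$. By \eqref{reg}, $s\in\ell^2$ for $\eta\in E^j$. Note that
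\begin{equation}\label{gap}
d(k+1)-d(k)=\frac12\Big(1+\frac{k^2-k-1}{k^2(k+1)^2}\Big)\ge\frac38\qquad(k\ge1).
\end{equation}
For a solution of \eqref{ssys} of class $C^1$ with values in $\ell^2$, and $k_0\ge1$, summation by parts gives
\begin{equation}\label{tail}
\frac12\frac d{dt}\sum_{k\ge k_0}|s_k|^2=-d_{k_0}\RE(s_{k_0-1}\bar s_{k_0})-\sum_{k\ge k_0}(d_{k+1}-d_k)|s_k|^2 .
\end{equation}
Indeed, the boundary term $d_{k+1}s_k\bar s_{k+1}$ tends to $0$ along a subsequence, because $d_k=O(k)$ and $\sum|s_ks_{k+1}|<\infty$.

For $j=0$ we have $d_1=q_1=0$. By \eqref{gap} and \eqref{tail}, $\sum_{k\ge1}|s_k|^2$ decays exponentially. On $E^0$ it must then vanish, so $\eta_k=0$ for $k\ge2$. By conjugation the same holds for $k\le-2$. Since $Le^{\pm in\theta}=0$ and $L1=\cos n\theta$, we find $E^0=\operatorname{span}\{1,e^{\pm in\theta}\}$.

{\bf Step 3. A decreasing quadratic form.}
Let $0<\alpha<1$ and $\beta=1-\alpha$. For $i\ge0$ put
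\[
a_i=d(\alpha+i),\quad b_i=d(\beta+i),\quad e_i=a_{i+1}-a_i,\quad p_i=s_{\alpha+i},\quad r_i=s_{\alpha-2-i},
\]
and let $p_{-1}=r_{-1}=\sigma=s_{\alpha-1}$. Then \eqref{ssys} reads
\begin{gather*}
\dot p_i=a_{i+1}(p_{i+1}-p_i)+a_i(p_i-p_{i-1}),\qquad \dot r_i=b_{i+1}(r_{i+1}-r_i)+b_i(r_i-r_{i-1}),\\
\dot\sigma=a_0(p_0-\sigma)+b_0(r_0-\sigma).
\end{gather*}
We replace $(\sigma,p_0,r_0)$ by the coordinates $P=p_0-\sigma$, $Q=r_0-\sigma$ and $Z=p_0+Q=r_0+P$. With $f_a=a_1(p_1-p_0)$ and $f_b=b_1(r_1-r_0)$,
\begin{equation}\label{PQZ}
\dot P=f_a-b_0Q,\qquad \dot Q=f_b-a_0P,\qquad \dot Z=f_a+f_b .
\end{equation}
Define the bounded form on $\ell^2$
\[
\mathcal B(s)=|Z|^2+2\RE(P\bar Q)+\sum_{i\ge1}\big(|p_i|^2+|r_i|^2\big).
\]
It has exactly one negative direction. By \eqref{tail} and \eqref{PQZ}, $-\frac12\frac d{dt}\mathcal B=\mathcal D_a+\mathcal D_b$, where
\begin{align*}
\mathcal D_a&=-\RE\big((\bar p_0+2\bar Q)f_a\big)+b_0|Q|^2+a_1\RE(p_0\bar p_1)+\sum_{i\ge1}e_i|p_i|^2\\
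&=a_1|Z|^2+e_1\Big|p_1-\frac{a_1}{e_1}Q\Big|^2+\Big(b_0-\frac{a_1a_2}{a_2-a_1}\Big)|Q|^2+\sum_{i\ge2}e_i|p_i|^2 .
\end{align*}
The form $\mathcal D_b$ is obtained by exchanging $(a,p,Q)$ with $(b,r,P)$. We check that the coefficient of $|Q|^2$ is positive. From
\[
\frac1{d(k)}=\frac1{(k-1)^2}+\frac3{2(k-1)}+\frac1{2(k+1)}
\]
we obtain
\[
\frac1{a_1}-\frac1{b_0}=\frac3\alpha-\frac\alpha{4-\alpha^2}>\frac83=\frac1{d(2)}>\frac1{a_2},
\]
which is the required inequality. The same holds with $\beta$ in place of $\alpha$. Together with \eqref{gap}, this proves
\begin{equation}\label{mono}
\frac d{dt}\mathcal B(s)\le-c\|s\|_{\ell^2}^2 .
\end{equation}

Consider a finite-dimensional subspace of $\ell^2$ which is invariant under \eqref{ssys} and has spectrum in $\{\RE z\ge0\}$. No eigenvalue is purely imaginary or zero, since $\mathcal B$ would be constant along the corresponding solution. So all solutions in the subspace tend to $0$ as $t\to-\infty$. By \eqref{mono}, $\mathcal B$ is negative definite on it. \emph{Its dimension is therefore at most one.}

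{\bf Step 4. Counting the eigenvalues.}
Let $1\le j\le n-1$. The kernel of $\eta\mapsto s$ in class $j$ has dimension at most one, and $L$ vanishes on it by \eqref{Lq}. By Step 3, $E^j$ carries at most one eigenvalue with positive real part, and this eigenvalue is simple. Its only other possible eigenvalue is $0$, with multiplicity at most one.

Now take $\eta\ne0$ with only the modes $k=\alpha$ and $k=\alpha-1$. Then $\mathcal B=2\RE(q_\alpha\bar q_{\alpha-1})$. Suppose $\mathcal B\le0$. This is so for $e^{ij\theta}$ and $e^{i(j-n)\theta}$, and for $\sin j\theta$ if $j=n/2$. By \eqref{mono}, $\mathcal B$ is negative for $t>0$ and $-\mathcal B$ grows exponentially. Since $-\mathcal B\le2|P||Q|\le C\|S(t)\eta\|^2$, the unstable eigenvalue exists and $\eta$ has a nonzero component along its eigenfunction $\varphi_j$. Let $\xi_j$ denote this component.

The system \eqref{ssys} is real and depends only on $\alpha$. By the uniqueness in Step 3, the eigenvalue is a real number $\lambda(\alpha)$. Complex conjugation exchanges the classes $j$ and $n-j$, so $\lambda(\alpha)=\lambda(1-\alpha)$, and we may take $\varphi_{n-j}=\bar\varphi_j$. On real functions $\xi$ then takes values in a real space $\Xi$ of dimension $n-1$. Modulo constants, the complexification of $V$ is spanned by one of the above functions in each nonzero class. Hence $\xi:V\to\Xi$ is an isomorphism, and $\mathcal H=W\oplus V$.

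The generalized kernel $E_c$ has dimension at most $3+(n-1)$. The map
\[
J\eta=\big(\langle\eta\rangle,\eta'(\theta_0),\dots,\eta'(\theta_{n-1})\big)
\]
is bounded from $X_0$ onto $\mathbb C^{n+1}$. It is invariant under $S(t)$, because $[U,\phi]'=U\phi''-U''\phi$ vanishes at each $\theta_j$. So $J=JP_c$, where $P_c$ is the spectral projection onto $E_c$. Since $\Omega'\in E_c\cap\ker J$, we obtain
\begin{equation}\label{center}
\dim E_c=n+2,\qquad E_c\cap\ker J=\operatorname{span}\{\Omega'\}.
\end{equation}
Finally, $L\eta=\langle\eta\rangle\cos n\theta$ on $E_c$, so Lemma \ref{qc} gives \eqref{expansion}. The bounds on $\lambda(\alpha)$ are proved in the Appendix.
\end{proof}

\section{Nonlinear instability and stability}\label{sec5}

All solutions in this section have $\omega_0-\Omega\in\mathcal H$. We call a solution \emph{$\eps$-close} on a time interval if $\|\omega-\Omega\|_{X_1}\le\eps$ there. We rescale the $\varphi_j$ so that $\|a\|_{X_1}\le\frac12|\xi(a)|$ for $a\in V$.

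\subsection{The difference of two solutions}
For two solutions and a time step $T$ we write
\[
\delta=\omega^1-\omega^2,\qquad N_i=\|\delta(iT)\|_{X_0},\qquad y_i=\xi(\delta(iT)),\qquad \Delta=|I(\omega^1)-I(\omega^2)| .
\]
The number $\Delta$ does not depend on time. Let $\Lambda=\operatorname{diag}(e^{\lambda(j/n)T})$.

\begin{lemma}\label{step}
There are $T,K\ge1$, with $|\Lambda y|\ge3|y|$, which have the following property. For each $\mu>0$ there is $\eps\in(0,\eps_1]$ such that two solutions which are $\eps$-close on $[0,t]$, $t\le T$, satisfy
\begin{equation}\label{s1}
\|\delta(t)\|_{X_0}\le KN_0,\qquad \Delta\le KN_0 .
\end{equation}
If they are $\eps$-close on $[0,T]$, then
\begin{equation}\label{s2}
|y_1-\Lambda y_0|\le\mu N_0,\qquad N_1\le\tfrac12N_0+K(|y_0|+\Delta).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{damp}(b) and Gronwall's inequality give $\|\delta(t)\|_{X_0}\le C(T)N_0$. On the arcs where $\zeta=1$, the $C^2$ norm of $\omega^i-\Omega$ is $O(\eps)$ and the $C^{1,1/2}$ norm of $\delta(0)$ is $O(N_0)$. So the zeros of the two data satisfy $|z_j^i-\theta_j|\le C\eps$ and $|z_j^1-z_j^2|\le CN_0$. Since $\Omega''(\theta_j)=0$, we have $(\omega^2)''=O(\eps)$ between these zeros. Therefore
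\begin{equation}\label{IJ}
|I(\omega^1)-I(\omega^2)-J\delta(0)|\le C\eps^{1/2}N_0 .
\end{equation}
This proves \eqref{s1}.

Equation \eqref{diff} can be written as
\[
\partial_t\delta=L\delta+(G\delta)(t,0)\,\Omega'+\mathcal N,\qquad \mathcal N=-(\tilde v\delta)'+2\tilde v'\delta-[v,\tilde\eta],
\]
and $\|\mathcal N\|_{H^{-1}}\le C\eps\|\delta\|$. As $S(t)\Omega'=\Omega'$, Duhamel's formula in $H^{-1}$ gives, for $t\le T$,
\[
\delta(t)=S(t)\delta(0)+b(t)\Omega'+e(t),\qquad |b(t)|\le C(T)N_0,\qquad\|e(t)\|_{H^{-1}}\le C(T)\eps N_0 .
\]
The same identity shows that $\|e(t)\|_{X_0}\le C(T)N_0$. By Lemma \ref{ehr}, for any $\kappa>0$ and $\eps$ small in terms of $\kappa$ and $T$,
\[
|\xi(e(t))|+|e(t,0)|+\|e(t)\|_{H^{-1}}\le\kappa N_0 .
\]
Since $\xi(\Omega')=0$, the first inequality in \eqref{s2} follows.

Put $\Pi\eta=\eta-\eta(0)\Omega'/\Omega'(0)$. Because $\delta(t,0)=0$, we have $\delta(t)=\Pi S(t)\delta(0)+\Pi e(t)$. By \eqref{center}, $\Pi P_c\eta$ is a linear function of $J\eta$. Hence \eqref{expansion} yields
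\[
\|\delta(t)\|_{H^{-1}}\le Ce^{-\gamma t}N_0+C(T)\big(|y_0|+|J\delta(0)|\big)+C\kappa N_0 ,
\]
where we may assume $\gamma\le\gamma_1$. Inserting this in \eqref{LY} and using \eqref{IJ}, we find
\[
N_1\le\big(C\sqrt T\,e^{-\gamma T}+C\kappa+C(T)\eps^{1/2}\big)N_0+C(T)(|y_0|+\Delta).
\]
Choose $T$ large, then $\kappa$ small, and then $\eps$ small.
\end{proof}

\begin{lemma}\label{cone}
Let $\mu\le1/(4K)$, and let $\eps$ be given by Lemma \ref{step}.

(i) If two solutions are $\eps$-close on $[0,mT]$ and $|y_0|\ge\mu(N_0+2K\Delta)$, then $|y_m|\ge2^m|y_0|$.

(ii) If two solutions are $\eps$-close on $[0,\infty)$, then $|y_0|\le\mu(N_0+2K\Delta)$. If also $\Delta=0$, then $N_m\le(3/4)^mN_0$ for all $m$.

(iii) There is $K_1$, independent of $\mu$, with the following property. Let $\eta=\omega-\Omega$ and $0\le\rho\le\rho_0:=\eps/(2K_1)$. If $\|\eta(0)\|_{X_1}\le\rho$ and $|\xi(\eta(iT))|\le\rho$ for $0\le i\le m$, then the solution exists on $[0,(m+1)T]$, and $\|\eta\|_{X_0}+\|\eta\|_{X_1}\le K_1\rho$ there.
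\end{lemma}

\begin{proof}
Under the hypothesis of (i), \eqref{s2} gives $|y_1|\ge2|y_0|$ and
\[
\mu(N_1+2K\Delta)\le\tfrac32\mu(N_0+2K\Delta)+\mu K|y_0|\le2|y_0|\le|y_1| .
\]
Iteration proves (i). In (ii) the sequence $y_m$ is bounded, so (i) forces $|y_m|\le\mu(N_m+2K\Delta)$ for every $m$. If $\Delta=0$, then \eqref{s2} gives $N_{m+1}\le\frac34N_m$.

For (iii) apply Lemma \ref{step} to the pair $(\omega,\Omega)$, as long as $\omega$ is $\eps$-close. We get $\Delta\le C\rho$ and $N_{i+1}\le\frac12N_i+C\rho$. Hence $\|\eta(t)\|_{X_0}\le C\rho$, and Lemma \ref{damp}(c) gives $\|\eta(t)\|_{X_1}\le C\rho$. These constants do not depend on $\mu$. Since $K_1\rho\le\eps/2$, a continuity argument and Lemma \ref{local} finish the proof.
\end{proof}

\subsection{The dichotomy}
\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\mu$ so small that $4K\mu\le1$, $K_1\mu\le1$ and
\begin{equation}\label{mu}
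\mu(1+2K^2)\|a\|_{X_0}\le\tfrac12|\xi(a)|\qquad(a\in V).
\end{equation}
By \eqref{s1} and \eqref{mu}, Lemma \ref{cone}(i) applies whenever $\delta(0)\in V$. We take $r\le\rho_0/2$ so small that $a\in V$ and $\|a\|_{X_1}\le r$ imply $|\xi(a)|\le\rho_0$.

{\bf Step 1. Construction of $\Phi$.}
Let $w\in W$ with $\rho:=2\|w\|_{X_1}\le\rho_0$, and let $\Xi_\rho$ be the closed ball of radius $\rho$ in $\Xi$. For the solution with $\eta(0)=w+a$ put $g_m(a)=\xi(\eta(mT))$. Define
\[
V_0=\{a\in V:|\xi(a)|\le\rho\},\qquad V_{m+1}=\{a\in V_m:|g_{m+1}(a)|\le\rho\}.
\]
By Lemma \ref{cone}(iii), $g_{m+1}$ is defined on $V_m$. It is continuous by \eqref{s1} and injective by Lemma \ref{cone}(i). In particular the sets $V_m$ are compact.

We claim that $g_m:V_m\to\Xi_\rho$ is a homeomorphism. This is clear for $m=0$. Assume it for $m$. Applying \eqref{s2} to $(\omega,\Omega)$, we can write $g_{m+1}\circ g_m^{-1}(y)=\Lambda y+\mathcal R(y)$, where $\mathcal R$ is continuous and $|\mathcal R|\le\mu K_1\rho\le\rho$. For $y^*\in\Xi_\rho$, the map $y\mapsto\Lambda^{-1}(y^*-\mathcal R(y))$ sends $\Xi_\rho$ into itself. It has a fixed point by Brouwer's theorem. So $g_{m+1}:V_{m+1}\to\Xi_\rho$ is onto, and the claim follows.

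Take $\Phi(w)$ in the intersection of the nested nonempty compact sets $V_m$. The corresponding solution is global, with $\|\eta(t)\|_{X_1}\le2K_1\|w\|_{X_1}$. For any two such solutions, Lemma \ref{cone}(ii), \eqref{s1} and \eqref{mu} give
\[
|\xi(\Phi(w^1)-\Phi(w^2))|\le2\mu(1+2K^2)\|w^1-w^2\|_{X_0}.
\]
Thus $\Phi(w)$ is unique, $\Phi$ is Lipschitz and $\Phi(0)=0$. When $\|w^i\|_{X_1}$ is smaller, the same inequality holds with a smaller $\mu$. This proves $\|\Phi(w)\|_{X_1}=o(\|w\|_{X_0})$.

{\bf Step 2. Escape.}
Let $a\ne\Phi(w)$, and compare $\omega$ with the solution starting from $\Omega+w+\Phi(w)$. As long as $|\xi(\eta(iT))|\le\rho_0$ for all $i\le m$, Lemma \ref{cone} gives $2^m|\xi(a-\Phi(w))|\le2\rho_0$. So there is a first time $t_*=mT$ with $|\xi(\eta(t_*))|>\rho_0$, and it obeys the stated bound. By Lemma \ref{cone}(iii), $\|\eta(t_*)\|_{X_0}\le K_1\rho_0$.

Put $\phi=\omega(t_*,\cdot+2\pi/n)-\omega(t_*,\cdot)$. Then $\xi_j(\phi)=(e^{2\pi ij/n}-1)\xi_j(\eta(t_*))$. Hence $|\xi(\phi)|\ge c\rho_0$, while $\|\phi\|_{X_0}\le2K_1\rho_0$. Lemma \ref{ehr} now gives \eqref{escape}.

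{\bf Step 3. Convergence.}
Let $a=\Phi(w)$ and $0\le\tau\le1$. The solutions $\omega(t+\tau)$ and $\omega(t)$ are $\eps$-close for all $t\ge0$ and have the same invariants. Lemma \ref{cone}(ii) and \eqref{s1} give
\[
\|\omega(t+\tau)-\omega(t)\|_{X_0}\le Ce^{-\gamma t}\|w\|_{X_1}.
\]
So $\omega(t)$ converges exponentially in $X_0$ to some $\omega_*$. By weak compactness, $\omega_*\in X_1$ and $\|\omega_*-\Omega\|_{X_1}\le C\|w\|_{X_1}$. Letting $t\to\infty$ in $\omega(t+1)-\omega(t)=-\int_t^{t+1}[u,\omega]$ shows that $[u_*,\omega_*]=0$. This proves (2).

{\bf Step 4. The limit.}
Convergence in $X_0$ implies $I(\omega_*)=I(\omega_0)$. By Lemma \ref{cone}(ii), $\omega_*$ depends only on this vector. By \eqref{center} and the density of $H^3$, the map $J:W\to\R^{n+1}$ has a linear right inverse $x\mapsto w_x$. By \eqref{IJ}, the continuous map $x\mapsto I(\Omega+w_x+\Phi(w_x))$ equals $I(\Omega)+x+o(|x|)$. By Brouwer's theorem it covers a neighborhood of $I(\Omega)$.

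The function $-A\sin n\theta+B(1-\cos n\theta)$ is a steady state with mean $B$ and with all slopes equal to $-nA$. If the slopes of $\omega_0$ are equal and $r$ is small, one of these functions is $\eps$-close and has the same invariants. It is then the limit, by Lemma \ref{cone}(ii).

In general $u_*$ is close to $U$ in $C^1$, so it has $2n$ simple zeros. Between consecutive zeros, $[u_*,\omega_*]=0$ says that $\omega_*$ is a constant multiple of $u_*$. Hence $\omega_*$ is Lipschitz. If $\omega_*\in C^1$, the constants agree across each zero, so $\omega_*=-\nu u_*$ on $\T$ for some constant $\nu$. Then $u_*'=-\nu Hu_*$, and $\omega_*$ has only the frequencies $0$ and $\pm\nu$. Closeness to $\Omega$ forces $\nu=n$, so the slopes are equal. This proves (3).
\end{proof}

\section{Nonlinear stability for large data}\label{sec6}

If $\omega$ solves \eqref{DG}, so does $A\omega(At,n\theta)$. It is therefore enough to prove Theorem \ref{thm3} for $n=A=1$. In this section constants may depend on $\omega_0$, and integrals without limits are over $(0,\pi)$. Set
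\[
f=-\omega,\qquad h=\frac f{\sin\theta},\qquad g=f'-\cos\theta,\qquad \chi=\cot\frac\theta2=\frac{\sin\theta}{1-\cos\theta}.
\]
The solution stays odd, and its zeros keep their slopes. So, while it exists, $h$ is continuous and positive on $[0,\pi]$, $u/f\in C^1[0,\pi]$ and $g=O(\theta)$. We define $F=F_1+F_2\ge0$ by
\begin{equation}\label{F}
F_1=\int\chi\,\frac{g^2}f\,d\theta,\qquad F_2=2\int(1+\cos\theta)\Big(\log h+\frac1h-1\Big)d\theta .
\end{equation}
For odd data the velocity is $u(\theta)=\int k(\theta,\phi)f(\phi)\,d\phi$, where
\begin{equation}\label{kernel}
k(\theta,\phi)=\frac2\pi\sum_{m\ge1}\frac{\sin m\theta\sin m\phi}m=\frac1\pi\operatorname{artanh}\frac{\sin\theta\sin\phi}{1-\cos\theta\cos\phi}\ge\frac{\sin\theta\sin\phi}{2\pi}.
\end{equation}

\begin{lemma}\label{lyap}
We have $\frac d{dt}F=-D_1-D_2$, where
\[
D_1=\int\frac uf\,\frac{g^2}{1-\cos\theta}\,d\theta\ge0,\qquad
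D_2=\iint k(\theta,\phi)\sin\theta\sin\phi\,\frac{(h(\theta)-h(\phi))^2}{h(\theta)h(\phi)}\,d\theta\,d\phi\ge0 .
\]
\end{lemma}

\begin{proof}
By \eqref{DG} and \eqref{slope},
\[
\partial_t\frac1f+\Big(\frac uf\Big)'=0,\qquad \partial_tg+ug'=fu''+u\sin\theta,\qquad u''=-Hg-\sin\theta .
\]
The function $\chi g^2u/f$ vanishes at $0$ and $\pi$. Also $\chi'=-1/(1-\cos\theta)$ and $\chi\sin\theta=1+\cos\theta$. Hence
\[
\frac d{dt}F_1=-D_1-2\int\chi\,gHg+2\int(1+\cos\theta)\Big(\frac uf-1\Big)g .
\]
Write $g=\sum_{m\ge1}g_m\cos m\theta$. Then $gHg=\frac12\sum_{l,m}g_lg_m\sin(l+m)\theta$, and $\int\chi\sin m\theta=\pi$ for $m\geq1$. So $\int\chi\,gHg=\frac\pi2g(0)^2=0$.

Next, $\partial_t\log h=u'-uf'/f$ and $((1+\cos\theta)\sin\theta)'=(1+\cos\theta)\cos\theta-\sin^2\theta$. Thus
\[
\frac d{dt}F_2=2\int u\sin\theta-2\int(1+\cos\theta)\frac uf\,g-2\int\frac uf\sin^2\theta .
\]
We have $\int(1+\cos\theta)g=\int f\sin\theta-\frac\pi2=\int u\sin\theta-\frac\pi2$. Adding the two identities gives
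\[
\frac d{dt}F=-D_1-2\int\Big(\frac uf-1\Big)\sin^2\theta .
\]
Since $\int k(\theta,\phi)\sin\phi\,d\phi=\sin\theta$,
\[
\int\Big(\frac uf-1\Big)\sin^2\theta=\iint k(\theta,\phi)\sin\theta\sin\phi\Big(\frac{h(\phi)}{h(\theta)}-1\Big)d\theta\,d\phi .
\]
Symmetrizing in $\theta$ and $\phi$, as in the classical ground state representation, we see that this equals $D_2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
{\bf Step 1. Pointwise bounds.}
By Lemma \ref{lyap}, $F(t)\le F(0)$. Put
\[
\ell(\theta,\phi)=\Big|\int_\theta^\phi\chi^{-1}\Big|=\Big|\log\frac{1+\cos\theta}{1+\cos\phi}\Big|\ge\frac{(\theta-\phi)^2}4 .
\]
Since $|(\sqrt{1+f})'|\le\frac12|g|f^{-1/2}+\frac12$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{osc}
\big|\sqrt{1+f(\theta)}-\sqrt{1+f(\phi)}\big|\le C\ell(\theta,\phi)^{1/2}.
\end{equation}
In particular $f(\theta)\le C(1+\ell(0,\theta))$, and
\begin{equation}\label{pt}
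|f(\theta)-\sin\theta|\le F_1^{1/2}\Big(\int_0^\theta f\chi^{-1}\Big)^{1/2}\le CF_1^{1/2}(1+\ell(0,\theta)).
\end{equation}
On $(0,\pi/2]$, the first inequality in \eqref{pt} and $f\le C$ give $f\le C\theta$. Using it once more, we get
\begin{equation}\label{near0}
|h(\theta)-1|\le C(F_1\theta)^{1/2}\qquad(0<\theta\le\pi/2).
\end{equation}
So there is $\vartheta\in(0,\pi/2)$, independent of $t$, with $|h-1|\le\frac12$ on $(0,\vartheta]$.

{\bf Step 2. Global existence.}
We show that $u'\le C$. By Step 1, $f$ is bounded in $L^1(\T)$ and in $H^1(-3\pi/4,3\pi/4)$. Hence $u'=-Hf$ is bounded for $|\theta|\le2\pi/3$. For $2\pi/3<\theta<\pi$, regard $f$ as a function of $y=1+\cos\theta<\frac12$. Since $f\ge0$,
\[
\pi u'(\theta)=-\,\mathrm{p.v.}\int_0^2\frac{f(x)}{x-y}\,dx\le-f(y)\log2+\int_0^{3y}\frac{|f(x)-f(y)|}{|x-y|}\,dx .
\]
By \eqref{osc}, $|f(x)-f(y)|\le C\sqrt{1+f(y)}\,|\log(x/y)|^{1/2}+C|\log(x/y)|$. The right side above is thus at most $-f(y)\log2+C\sqrt{1+f(y)}\le C$.

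Now \eqref{slope} and Cotlar's identity $2H(\omega'H\omega')=(H\omega')^2-(\omega')^2$ give
\[
\frac d{dt}\|\omega'\|^2=\int_\T u'(H\omega')^2\le C\|\omega'\|^2 .
\]
So the solution is global and $\|\omega'(t)\|\le Ce^{C_0t}$ for some $C_0>0$.

{\bf Step 3. Decay of $F$.}
By Step 1, $\int f\sin\theta\ge c$. Then \eqref{kernel} gives $u\ge c\sin\theta$, and so $D_1\ge cF_1$. To bound $F_2$ we use $\log h+1/h-1\le(h-1)^2/h$. By \eqref{near0}, the interval $(0,\vartheta)$ contributes at most $CF_1$. For $\phi<\vartheta<\theta$,
\[
\frac{(h(\theta)-1)^2}{h(\theta)}\le3\,\frac{(h(\theta)-h(\phi))^2}{h(\theta)h(\phi)}+\frac{CF_1}{h(\theta)} .
\]
Multiply by $\sin^2\theta\sin^2\phi$ and integrate. By \eqref{kernel}, the first term on the right gives at most $CD_2$. The inequality $1/h\le2(\log h+1/h-1)+2$ shows that $\int\sin^2\theta/h\le C(1+F_2)\le C$, so the second gives at most $CF_1$. Since $1+\cos\theta\le C\sin^2\theta$ on $(\vartheta,\pi)$, we obtain $F_2\le C(F_1+D_2)$. Hence $F\le C(D_1+D_2)$, and $F(t)\le Ce^{-ct}$.

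{\bf Step 4. Convergence in $X_1$.}
Let $\eta=\omega+\sin\theta$ and $\tau=e^{-4C_0t}$. For $0\le\theta\le\pi-\tau$, \eqref{pt} gives $|\eta|\le C(1+t)F_1^{1/2}$. For $\pi-\tau\le\theta\le\pi$ we have $|\eta|\le\tau^{1/2}\|\eta'\|\le Ce^{-C_0t}$. Splitting the singular integral at distance $\tau$ gives
\[
\|H\eta\|_{L^\infty}\le C(1+t)\|\eta\|_{L^\infty}+C\tau^{1/2}\|\eta'\| .
\]
So $\|\eta\|_{L^\infty}+\|H\eta\|_{L^\infty}\le Ce^{-ct}$. For large $t$ we may therefore use \eqref{low} with $m=1$ and $\delta=\eta$. There $R_1^*=0$ and $\|R_1\|\le C\|\eta\|$. Moreover $\|\zeta\eta'\|^2\le2\int_0^{\pi/2}g^2\le CF_1$. It follows that $\|\eta\|_{H^1}$ decays exponentially. By Lemma \ref{damp}(c), so does $\|\eta\|_{X_1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Normalize $\omega_0'(0)=-1$. A nearby datum $\check\omega_0$ has a zero near $0$. After a small rotation we may assume $\check\omega_0(0)=0$. Given a small $\kappa>0$, choose $t_1$ with $\|\omega(t)-\Omega\|_{H^1}\le\kappa$ for $t\ge t_1$. By Lemma \ref{local}, $\|\check\omega(t_1)-\Omega\|_{X_1}\le R$, with one constant $R$ for all data near $\omega_0$. Choose $t_2$ with $Re^{-\gamma_1(t_2-t_1)}\le\kappa$. In a smaller neighborhood, $\|\check\omega-\Omega\|_{H^1}\le2\kappa$ on $[t_1,t_2]$. Lemma \ref{damp}(c) then gives $\|\check\omega(t_2)-\Omega\|_{X_1}\le C\kappa\le r$. Now apply Theorem \ref{thm2} with $n=1$. Uniform convergence follows by interpolation between $L^2$ and $H^1$.
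\end{proof}

\section{Appendix}

We prove the bounds on $\lambda=\lambda(\alpha)$ in Theorem \ref{thm1}, in the notation of Section \ref{sec4}. Let $s$ be a real eigenvector. For $i\ge1$, \eqref{tail} becomes
\[
-a_ip_{i-1}p_i=\sum_{l\ge i}(\lambda+e_l)p_l^2 .
\]
So $a_ip_i=-t_ip_{i-1}$ with $0\le t_i\le a_i^2/(\lambda+e_i)$, where $t_i=0$ if $p_{i-1}=0$. If $p_0\ne0$, the equation for $p_1$ gives $t_1=a_1^2/(\lambda+e_1+t_2)$. We have $f_a=-\kappa_ap_0$ with $\kappa_a=a_1+t_1$, and likewise $f_b=-\kappa_br_0$.

{\bf A. The case $\alpha=\frac12$.} Exchanging $p$ and $r$ is a symmetry, so the eigenvector is even or odd under it. It is odd, because $\mathcal B(s)<0$. Thus $Z=0$ and $p_0=P=-Q\neq0$. Here $a_0=\frac34$, $a_1=\frac5{36}$, $a_2=\frac{63}{100}$ and $a_3=\frac{225}{196}$. By \eqref{PQZ},
\[
\lambda=a_0-a_1-t_1=\tfrac{11}{18}-t_1 .
\]
From $t_1\le a_1^2/e_1<0.04$ we get $\lambda>0.57$. Then $t_1<0.019$, so $\lambda>0.59$. It follows that $t_2<0.36$ and $t_1>0.013$, so $\lambda<0.6$.

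{\bf B. The limit $\alpha\to0$.} Since $p_0=Z-Q$ and $r_0=Z-P$, \eqref{PQZ} is a homogeneous linear system for $(P,Q,Z)$. This vector is nonzero because $\mathcal B(s)<0$. With $A=a_0-\kappa_b$ and $B=b_0-\kappa_a$, the vanishing of the determinant reads
\[
(\lambda+\kappa_a+\kappa_b)(\lambda^2-AB)=A\kappa_a^2+B\kappa_b^2-2\lambda\kappa_a\kappa_b .
\]
As $\alpha\to0$ we have $c\le\kappa_b\le C$, $a_1=O(\alpha^2)$ and $\kappa_a=a_1+O(\alpha^4)$. The formula for $d$ gives $A=\frac1{2\alpha^2}(1+O(\alpha))$ and $B=3\alpha^3+O(\alpha^4)$. Hence $\lambda^2=AB+O(\alpha^2)=\frac32\alpha+O(\alpha^2)$.

\end{document}
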